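\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bX}{\mathbf X}
\newcommand{\bR}{\mathbf R}

\title[Fractal bounds for Pollicott--Ruelle resonances]
{Fractal bounds for Pollicott--Ruelle resonances of open systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the Dyatlov--Guillarmou continuation theorem for
open hyperbolic systems: the resolvent is a quotient of two entire functions whose
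growth is controlled by the dimension $1+\delta$ of the trapped set. For smooth
flows this gives a fractal Weyl upper bound on resonances in strips. For $s$-Gevrey
flows in dimension $n$ both functions have order at most $n+(s-1)\delta$, and
examples show that this exponent is optimal.
\end{abstract}

\maketitle

\addtocounter{section}{1}

The resolvent and the zeta function of an \emph{open hyperbolic system} were
continued meromorphically to $\mathbb C$ by Dyatlov--Guillarmou~\cite{DG}. Their
theorem gives no bound on the size of the continuation or on the number of its
poles, the \emph{Pollicott--Ruelle resonances}. The counting bounds found since
then by Jin--Tao~\cite{JT} and J\'ez\'equel~\cite{Je2} involve the dimension of the
ambient manifold, however thin the trapped set may be.

Here we estimate the continuation in terms of the dimension of the trapped set.
We obtain:
\begin{itemize}
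\item growth bounds for the resolvent and the dynamical determinant
(Theorem~\ref{t:main}) and for the Ruelle zeta function (Theorem~\ref{t:zeta});
\item fractal bounds on the number of resonances, in strips for smooth systems and
in disks for Gevrey systems (Theorem~\ref{t:count});
\item Gevrey systems with a matching lower bound in disks (Theorem~\ref{t:sharp}).
\end{itemize}

Our hypotheses are (A1)--(A5) of~\cite{DG}, which we group as follows.
\begin{enumerate}
\item[\textbf{(H1)}] $X$ is a smooth vector field without zeros, with flow
$\varphi^t$, on a compact manifold $\overline\cU$ of dimension $n\geq2$ with
interior $\cU$. The boundary may be empty. A boundary defining function $\rho\geq0$
satisfies $X^2\rho<0$ on $\{\rho=X\rho=0\}$.
\item[\textbf{(H2)}] The trapped set $K=\bigcap_t\varphi^t(\overline\cU)$ is
nonempty and hyperbolic, with splitting $\mathbb RX\oplus E_s\oplus E_u$.
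\item[\textbf{(H3)}] $\bX$ is a first order differential operator on a complex
vector bundle $\cE$ over $\overline\cU$, and $\bX(au)=(Xa)u+a\bX u$ for functions
$a$ and sections $u$.
\end{enumerate}
We fix exponents $\delta\in(0,n-1]$ and $\beta\in[0,1]$ such that
\begin{gather}
\label{e:delta}
K\text{ can be covered by }O(h^{-1-\delta})\text{ balls of radius }h,
\quad 0<h\leq1,\\
\label{e:beta}
E_s\oplus E_u\text{ is $\beta$-H\"older continuous on }K.
\end{gather}
These conditions do not restrict the system. One may take $\delta=n-1$, or any
$\delta$ such that $1+\delta$ exceeds the upper box dimension of $K$. Some
$\beta>0$ is always allowed, and $\beta=1$ is allowed for contact flows.

We call the system \emph{$s$-Gevrey}, $s\geq1$, if $\cE,X,\bX$ extend to a
neighborhood of $\overline\cU$ on which the transition maps and the coefficients
locally satisfy $|\partial^\nu u|\leq C^{1+|\nu|}\nu!^s$. The boundary only has to
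be smooth.

\smallsection{Growth of the resolvent}
For $\Re\lambda\gg1$ define the resolvent and the dynamical determinant by
\begin{equation}
\label{e:def}
\begin{aligned}
\bR(\lambda)f&=\int_0^\infty (e^{-t(\bX+\lambda)}f)|_{\cU}\,dt,
\qquad f\in C_0^\infty(\cU;\cE),\\
D(\lambda)&=\exp\Big(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\,
\frac{e^{-\lambda T_\gamma}\tr\alpha_\gamma}{|\det(I-\mathcal P_\gamma)|}\Big).
\end{aligned}
\end{equation}
Here $\gamma$ runs over the closed orbits in $K$, with period $T_\gamma$ and
primitive period $T_\gamma^\sharp$. The maps $\alpha_\gamma$ and
$\mathcal P_\gamma$ are induced by $e^{-T_\gamma\bX}$ on a fiber of $\cE$ and by
$d\varphi^{-T_\gamma}$ on $E_s\oplus E_u$. By \cite[Theorems~1 and~4]{DG}, $\bR$ is
meromorphic in $\mathbb C$, $D$ is entire, and the zeros of $D$ are the resonances,
with their multiplicities.

For $A:C_0^\infty(\cU;\cE)\to\mathcal D'(\cU;\cE)$ put
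$$
\|A\|_N=\sup\{|\langle Af,g\rangle|:\ \|f\|_{C^N}\leq1,\ \|g\|_{C^N}\leq1\}.
$$
Here $f$ is a section of $\cE$ and $g$ is an $\cE^*$-valued density, both smooth and
compactly supported in $\cU$. The $C^N$ norm is the supremum of all derivatives of
order at most $N$ in a fixed finite atlas, which is Gevrey if the system is. Write
$\langle\lambda\rangle=1+|\lambda|$.

\begin{theo}
\label{t:main}
Assume {\rm(H1)--(H3)}. Then $D(\lambda)\bR(\lambda)$ is entire, and the following
bounds hold.

1. For each $A\geq0$ there are $C,N$ such that
$$
|D(\lambda)|+\|D(\lambda)\bR(\lambda)\|_N\leq
\exp\big(C\langle\lambda\rangle^{\delta/(1+\beta)}\big),\qquad\Re\lambda\geq-A.
$$

2. If the system is $s$-Gevrey, there is $C$ such that for all
$\lambda\in\mathbb C$, with $\sigma=1+\max(0,-\Re\lambda)$ and
$N=\lceil C\sigma\rceil$,
\begin{align*}
|D(\lambda)|+\|D(\lambda)\bR(\lambda)\|_N
&\leq\exp\big(C\sigma^{n+(s-1)\delta}
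+C\sigma^n(\langle\lambda\rangle/\sigma)^{\delta/(1+\beta)}\big)\\
&\leq\exp\big(2C\langle\lambda\rangle^{n+(s-1)\delta}\big).
\end{align*}
\end{theo}

\smallsection{Counting resonances}
We count resonances with multiplicity and let $\mathcal N(r)$ be their number in
$\{|\lambda|\leq r\}$.

\begin{theo}
\label{t:count}
Assume {\rm(H1)--(H3)}. For each $A\geq0$, the number of resonances in
$\{\Re\lambda\geq-A,\ |\Im\lambda-E|\leq1\}$ is
$O(\langle E\rangle^{\delta/(1+\beta)})$. If the system is $s$-Gevrey, then
$\mathcal N(r)=O(r^{n+(s-1)\delta})$ as $r\to\infty$.
\end{theo}

The exponent $n+(s-1)\delta$ cannot be lowered in either theorem:

\begin{theo}
\label{t:sharp}
Let $n\geq3$, $s>1$, and $0<\delta<n-1$. There is an $s$-Gevrey system in dimension
$n$ satisfying {\rm(H1)--(H3)} and~\eqref{e:delta}, with $K$ of box dimension
$1+\delta$ and $\bX=X-V$ for a real function $V$, such that
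$$
C^{-1}r^{n+(s-1)\delta}\leq\mathcal N(r)\leq Cr^{n+(s-1)\delta}
\quad\text{for all large }r.
$$
If $\delta<n-2$, there is such a system with $V=0$.
\end{theo}

\smallsection{Ruelle zeta function}
For $V\in C^\infty(\overline\cU;\mathbb C)$ let
$\zeta_V(\lambda)=\prod_\gamma\big(1-e^{-\int_\gamma(\lambda+V)}\big)$, the product
being over primitive closed orbits. No orientability is assumed.

\begin{theo}
\label{t:zeta}
The function $\zeta_V$ is a quotient of two entire functions which obey the bound on
$D$ in part~1 of Theorem~\ref{t:main}. They obey the bound in part~2 if $X$ and $V$
are $s$-Gevrey.
\end{theo}

\smallsection{Motivation and discussion}
In quantum scattering, counting bounds involving the dimension of the trapped set go
back to Sj\"ostrand~\cite{Sj}; see also~\cite{NSZ}. Jin--Tao~\cite{JT} expected a
law of this kind for open hyperbolic systems, and proved the bound
$O(\langle E\rangle^n)$ for the windows of Theorem~\ref{t:count}. Our exponent is
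smaller for every system. It agrees with the exponents known in special cases:
\begin{itemize}
\item $(n-1)/(1+\beta)$ for Anosov flows, due to Faure--Tsujii~\cite{FT}, following
Datchev--Dyatlov--Zworski~\cite{DDZ} in the contact case;
\item the dimension $\delta/2$ of the limit set for Selberg zeta functions of
Schottky groups, due to Guillop\'e--Lin--Zworski~\cite{GLZ}; see~\cite{AFW} for
related open maps.
\end{itemize}
Theorem~\ref{t:count} gives the exponent $\delta/2$ for all the geodesic flows of
variable curvature in~\cite[\S6]{DG}. We prove no lower bound in strips.

In disks, the exponent $n$ for analytic flows comes from the work of Rugh~\cite{Ru}
and Fried~\cite{Fr}. Guedes Bonthonneau--J\'ez\'equel~\cite{GJ} obtained $ns$ for
Gevrey Anosov flows. The closest result to ours is that of
J\'ez\'equel~\cite[Theorems~3 and~4]{Je2}. For basic sets of $s$-Gevrey flows,
$s>1$, it bounds $\mathcal N$ and $\log|D|$ with the exponent $1+(n-1)s$, and the
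second bound loses a logarithm when this number is an integer. We lower the exponent
by $(s-1)(n-1-\delta)$, reaching the optimal value. For Anosov flows
($\delta=n-1$) our counting bounds are those of~\cite{FT,Je2}. Even there,
Theorem~\ref{t:main} removes the logarithm, which was suspected in~\cite{Je2} to be
an artifact, and it covers the resolvent, which the method of~\cite{Je2} does not
reach.

\smallsection{Previous work and methods of the proofs}
As in~\cite{Ru,Fr,Je2}, we pass to maps between transversals. Those papers use Markov
partitions, which express $D$ as a quotient of determinants. We instead
\emph{mark} each crossing $x$ of a transversal with a probability $\theta(x)$, where
$\theta$ is a smooth cutoff, and use the operator which passes from one marked
crossing to the next. Since probabilities add up to one, every orbit is counted
exactly once. A single operator then describes both $D$ and $\bR$, and $\theta$ may
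be chosen depending on $\lambda$.

The other ingredients are adapted from earlier work. Covering a fractal by balls of
a radius $h$ depending on $\lambda$ is the idea of~\cite{GLZ}, and the scale
$h=|\lambda|^{-1/(1+\beta)}$ was identified in~\cite{FT}. Our weights come from an
escape function, as in Faure--Sj\"ostrand~\cite{FS}. The splitting into a triangular
part and a trace class part, with its determinant formula, follows
Baladi--Tsujii~\cite{BT}. Linear horseshoes with weights defined on the shift space
were used to produce examples by J\'ez\'equel~\cite{Je1}.

The exponents arise as follows. Reaching $\Re\lambda=-\sigma$ takes $N\sim\sigma$
derivatives, and up to that order a Gevrey map obeys analytic estimates on balls of
radius $h\leq cN^{1-s}$. There are $O(h^{-\delta})$ balls. If
$|\lambda|h^{1+\beta}\leq N$, each of them contributes $O(N^n)$ to $\log|D|$.

\smallsection{Structure of the paper}
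We collect dynamical facts in \S\ref{s:dyn} and analytic ones in \S\ref{s:an}. The
transfer operator is built and estimated in \S\ref{s:op}. In \S\ref{s:det} we
relate it to $D$ and $\bR$ and deduce Theorems~\ref{t:main}, \ref{t:count},
and~\ref{t:zeta}. The examples of Theorem~\ref{t:sharp} occupy \S\ref{s:ex}.

\section{Dynamical preliminaries}
\label{s:dyn}

\subsection{Basic properties}

By~\cite[\S2.1]{DG}, the system extends smoothly to a closed manifold in such a way
that an orbit segment with endpoints in $\cU$ lies in $\cU$. Moreover
$K\subset\cU$, and a point whose orbit stays in $\overline\cU$ for $|t|\leq T$ is at
distance $o(1)$ from $K$, uniformly as $T\to\infty$. We write
$$
e^{-t\bX}f(x)=\alpha_t(x)f(\varphi^{-t}x),\qquad q=n-1.
$$
We need the standard exponential rate for this convergence.

\begin{lemm}
\label{l:exp}
There are $C,c>0$ such that $\dist(x,K)\leq Ce^{-cT}$ whenever
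$\varphi^tx\in\overline\cU$ for all $|t|\leq T$.
\end{lemm}

\begin{proof}
After deleting a bounded time interval at each end, the segment is as close to $K$
as we wish. Replace its points at integer times by nearest points of $K$, and
continue by true orbits at both ends. By the shadowing theorem~\cite[Chapter~5]{FH},
this pseudo-orbit is closely followed by an orbit, up to a time change with
derivative close to $1$. That orbit stays in $\cU$, so it lies in $K$.

Let $v_m=v_m^s+v_m^u$, $|m|\leq cT$, be the displacement of the orbit of $x$ from it,
measured in the transversals $\exp(E_s\oplus E_u)$ at multiples of a large fixed
time. Use the norm $|v|=\max(|v^s|,|v^u|)$. Hyperbolicity gives
$$
|v^u_{m+1}|\geq4|v^u_m|-C|v_m|^2,\qquad |v^s_{m-1}|\geq4|v^s_m|-C|v_m|^2.
$$
As the $v_m$ are small, $|v_m|\leq\frac12\max(|v_{m-1}|,|v_{m+1}|)$. Iterating from
$m=0$ proves the lemma.
\end{proof}

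\subsection{Transversals}

The next construction is in the spirit of Bowen--Walters~\cite{BW}.

\begin{lemm}
There are a finite union $\Sigma\Subset\cU$ of open $q$-dimensional disks, whose
closures are disjoint and transverse to $X$, and a compact set $S\subset\Sigma$,
such that every orbit in $K$ meets the interior of $S$ in $\Sigma$.
\end{lemm}

\begin{proof}
Take finitely many transverse coordinate disks $\Delta$, for which
$(y,t)\mapsto\varphi^ty$ embeds $\Delta\times[0,\varepsilon]$ in $\cU$, and compact
sets $\Delta'\subset\Delta$ such that every orbit in $K$ meets some $\Delta'$. We
treat them one at a time. For $y\in\Delta'$, the segment
$\varphi^{[0,\varepsilon]}y$ meets the closed disks already constructed finitely
often. So there are a closed disk $\Delta_y\subset\Delta$ centered at $y$ and an
interval of times $t$ for which $\varphi^t\Delta_y$ misses them. Cover $\Delta'$ by
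the interiors of finitely many disks $\frac12\Delta_y$ and choose distinct such
times $t_y$. Add the interiors of the disks $\varphi^{t_y}\Delta_y$ to $\Sigma$, and
the sets $\varphi^{t_y}(\frac12\Delta_y)$ to $S$.
\end{proof}

We identify $\Sigma$ with a union of well separated balls in $\mathbb R^q$ and
trivialize $\cE$ over it. By compactness there are $t_*,T_1>0$ such that successive
crossings of $\overline\Sigma$ by an orbit are at least $t_*$ apart in time, and
\begin{equation}
\label{e:return}
x\in K\quad\Longrightarrow\quad\varphi^{-t}x\in S\ \text{ for some }t\in[1,T_1-1].
\end{equation}

Fix a compact neighborhood $S'\subset\Sigma$ of $S$. Suppose that $x\in K\cap S$,
$0<|t|\leq T_1+3$, and $\varphi^{-t}x\in S'$. The implicit function theorem gives a
smooth function $\tau$ near $x$ in $\Sigma$ with
$$
\tau(x)=t,\qquad F(y):=\varphi^{-\tau(y)}y\in\Sigma.
$$
We call $(\tau,F)$ a \emph{branch at $x$}. The number of branches at $x$ is bounded.
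The pairs $(x,t)$ above form a compact set. Hence all branches are defined on balls
of a fixed radius, where $F$ is a diffeomorphism, and they are restrictions of
finitely many maps which are smooth near compact sets. For small $h$ we have:
\begin{enumerate}
\item[\textbf{(B)}] Let $x\in K\cap S$, $y\in\Sigma$, $|y-x|\leq3h$, and
$0<|t|\leq T_1+2$. If $\varphi^{-t}y$ is a point of $\Sigma$ within $3h$ of $S$, then
$t=\tau(y)$ for exactly one branch at $x$.
\end{enumerate}
Indeed, $\varphi^{-t'}x\in S'$ for exactly one $t'=t+O(h)$. The corresponding branch
has $|\tau(y)-t|<t_*$, which forces $\tau(y)=t$.

There are a constant $C$ and numbers $r_N>0$, $N\in\mathbb N$, such that for every
branch and for $\Phi$ equal to $\tau$, $F$, or $\alpha_{\tau(\cdot)}(\cdot)$,
\begin{equation}
\label{e:rN}
\sum_{2\leq|\nu|\leq N+1}\frac{(2h)^{|\nu|}}{\nu!}|\partial^\nu\Phi|\leq Ch^2,
\qquad 0<h\leq r_N.
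\end{equation}
Indeed, for fixed $N$ the terms with $|\nu|\geq3$ are $O(h^3)$.

If the system is $s$-Gevrey, then so are the disks and the maps $\Phi$, because the
Gevrey class is stable under composition, implicit functions, and solving ordinary
differential equations~\cite{Ko}. Since $\nu!\leq2(N+1)^{|\nu|-2}$
in~\eqref{e:rN}, the sum is then at most
$Ch^2\sum_{m\geq2}m^q(ChN^{s-1})^{m-2}$. So we may take
\begin{equation}
\label{e:gevrey}
r_N=cN^{1-s}.
\end{equation}
Below we often require $h$ to be smaller than a constant independent of $N$. We
include this in the choice of $r_N$, which only changes $c$ in~\eqref{e:gevrey}.

\subsection{The escape function and the invariant one-form}

Let $\omega(x)$, $x\in K$, be the covector with $\omega(X)=1$ and kernel
$E_s\oplus E_u$. For $x\in K\cap S'$ we use the same letter for its restriction to
$T_x\Sigma$. It is $\beta$-H\"older by~\eqref{e:beta}.

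\begin{lemm}
\label{l:escape}
There is a continuous function $G(x,\xi)$ of $x\in K\cap S'$ and
$\xi\in T^*_x\Sigma$, homogeneous of degree one and uniformly Lipschitz in $\xi$,
such that every branch at $x$ with $\tau(x)>0$ satisfies
\begin{align}
\label{e:G}
G(x,dF(x)^T\xi)&\leq G(F(x),\xi)-c|\xi|,\\
\label{e:omega}
d\tau(x)&=\omega(x)-dF(x)^T\omega(F(x)).
\end{align}
\end{lemm}

\begin{proof}
We have $dF(x)v=d\varphi^{-\tau(x)}v-(d\tau(x)v)X$. Applying the invariant form
$\omega$ gives~\eqref{e:omega}.

Identify $T^*_x\Sigma$ with the annihilator of $X(x)$. Then $dF(x)^T$ becomes the
map $\Psi^{\tau(x)}$, where $\Psi^t=(d\varphi^t)^{-T}$. Over $K$, an element of the
annihilator splits continuously and invariantly as $\xi=\xi_s+\xi_u$, where
$\Psi^t\xi_s$ and $\Psi^{-t}\xi_u$ decay exponentially as $t\to+\infty$. Put
$$
G(x,\xi)=\int_0^\infty\big(|\Psi^t\xi_s|-|\Psi^{-t}\xi_u|\big)\,dt.
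$$
Its derivative along $\Psi^t$ is $-|\xi_s|-|\xi_u|\leq-|\xi|$. Since
$\tau(x)\geq t_*$, this gives~\eqref{e:G}.
\end{proof}

\section{Analytic preliminaries}
\label{s:an}

\subsection{Nonstationary phase with $N$ derivatives}

For a smooth function $u$ near $y\in\mathbb R^q$ put
$$
[u](y)=\sum_{|\nu|\leq N}\frac{|\partial^\nu u(y)|}{\nu!},\qquad [u]'=[u]-|u|.
$$
Thus $[u]$ is the $\ell^1$ norm of the Taylor polynomial of $u$, in the algebra of
polynomials modulo terms of degree above $N$. Expanding in power series gives
\begin{equation}
\label{e:algebra}
[uv]\leq[u][v],\qquad [e^u]\leq|e^u|e^{[u]'},\qquad
[1/u]\leq2/|u|\ \text{ if }[u]'\leq|u|/2.
\end{equation}

We use the following fact~\cite[Theorem~1.4.2]{Ho}. Given a compact set in
$\mathbb R^q$ and a decreasing sequence $d_m>0$ with $\sum d_m<d$, there is a smooth
$\chi$ with values in $[0,1]$, equal to $1$ on the set and supported in its
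$d$-neighborhood, such that
\begin{equation}
\label{e:hormander}
|\partial^\nu\chi|\leq C^{|\nu|}/(d_1\cdots d_{|\nu|}),\qquad C=C(q).
\end{equation}
Taking $d_1,\dots,d_N$ comparable to $1/N$ gives an Ehrenpreis cutoff $\psi$, equal
to $1$ on $\{|y|\leq1\}$ and supported in $\{|y|<3/2\}$, with
$|\partial^\nu\psi|\leq(CN)^{|\nu|}$ for $|\nu|\leq N$. Composing Taylor polynomials,
we get for every smooth map $f$ into $\mathbb R^q$
\begin{equation}
\label{e:cutoff}
[\psi\circ f]\leq\exp(CN[f]').
\end{equation}
Let $\mathbb B=\{|y|<3\}\subset\mathbb R^q$.

\begin{lemm}
\label{l:phase}
Given $c_0>0$, there are $\varepsilon,C>0$ independent of $N$ with the following
property. If $\Phi$ is real, $c_0\leq|\nabla\Phi|\leq c_0^{-1}$ and
$[\nabla\Phi]'\leq\varepsilon$ on $\mathbb B$, then
$$
\Big|\int e^{iR\Phi}a\,dy\Big|\leq(CN/R)^N\sup[a],\qquad
a\in C_0^\infty(\mathbb B),\ R>0.
$$
\end{lemm}

\begin{proof}
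By~\eqref{e:algebra}, $Y=\nabla\Phi/|\nabla\Phi|^2$ has $[Y]\leq C$. Each integration
by parts replaces $a$ by $iR^{-1}\operatorname{div}(aY)$. The seminorms
$$
[u]_m=\sum_{|\nu|\leq m}(m/N)^{|\nu|}\frac{|\partial^\nu u|}{\nu!},
\qquad 0\leq m\leq N,
$$
are submultiplicative, with $[u]_0=|u|$ and $[u]_N=[u]$. The inequality
$kr_1^{k-1}(r_2-r_1)\leq r_2^k$, valid for $0\leq r_1<r_2$, gives
$[\partial u]_{m-1}\leq N[u]_m$ for each partial derivative $\partial$. Hence
$[\operatorname{div}(uY)]_{m-1}\leq CN[u]_m$. Apply this for $m=N,\dots,1$.
\end{proof}

\subsection{Determinants}

We write $s_m(A)$ for the singular values of $A$.

\begin{lemm}
\label{l:fredholm}
Let $L=L_0+L_1$ act on a Hilbert space, with $\|L_0\|\leq1/2$ and $L_1$ of trace
class. Put $Q=(1-L_0)^{-1}L_1$. If $1-L$ is invertible, then
\begin{equation}
\label{e:fred1}
|\det(1-Q)|\,\big(1+\|(1-L)^{-1}\|\big)\leq3\prod_m\big(1+2s_m(L_1)\big).
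\end{equation}
If $\|L_1\|<1/2$, then
\begin{equation}
\label{e:fred2}
\det(1-Q)=\exp\Big(-\sum_{m\geq1}\frac1m\tr(L^m-L_0^m)\Big).
\end{equation}
\end{lemm}

\begin{proof}
Both $|\det(1-Q)|$ and $\|\det(1-Q)(1-Q)^{-1}\|$ are at most
$\prod(1+s_m(Q))$, see~\cite[\S IV.1 and Theorem~V.5.1]{GK}. Since
$(1-L)^{-1}=(1-Q)^{-1}(1-L_0)^{-1}$, we get~\eqref{e:fred1}. If $\|L_1\|<1/2$ and
$|z|\leq1$, the logarithmic derivative of $\det\big((1-zL_0)^{-1}(1-zL)\big)$ is
$\tr\big(L_0(1-zL_0)^{-1}-L(1-zL)^{-1}\big)$. Integrating from $0$ to $1$
gives~\eqref{e:fred2}.
\end{proof}

\section{Properties of the transfer operator}
\label{s:op}

In this section $N\geq8n$ is a large integer and $0<h\leq r_N$. Constants do not
depend on $N$, $h$, or $\lambda$.

\subsection{Construction}

Let $\{x_j\}_{j=1}^J$ be a maximal $h/2$-separated subset of $K\cap S$. The points
$\varphi^{mh}x_j\in K$, for integers $0\leq m\leq t_*/(2h)$, are $ch$-separated.
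So~\eqref{e:delta} gives
\begin{equation}
\label{e:J}
J\leq Ch^{-\delta}.
\end{equation}
On $\Sigma$ put $B_j=x_j+h\mathbb B$ and
\begin{gather*}
\psi_j(x)=\psi\Big(\frac{x-x_j}{h}\Big),\qquad
\tilde\psi_j(x)=\psi\Big(\frac{x-x_j}{2h}\Big),\\
\theta_j=\psi_j\prod_{j'<j}(1-\psi_{j'}),\qquad
\theta=\sum_j\theta_j=1-\prod_j(1-\psi_j).
\end{gather*}
The balls $B_j$ have bounded overlap, $\tilde\psi_j\in C_0^\infty(B_j)$, and
$\tilde\psi_j\theta_j=\theta_j$. Also $0\leq\theta\leq1$, and $\theta=1$ within
$h/2$ of $K\cap S$. Extend $\theta$ by zero outside $\Sigma$ and define the finite
product
$$
p(x,t)=\prod_{0<t'<t}\big(1-\theta(\varphi^{-t'}x)\big).
$$
It is the probability that no crossing between $\varphi^{-t}x$ and $x$ is marked.
By~\eqref{e:return}, there is $c_1>0$ such that
\begin{equation}
\label{e:stop}
\dist(x,K)\leq c_1h,\quad t\geq T_1\quad\Longrightarrow\quad p(x,t)=0.
\end{equation}

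An \emph{edge} $e$ from $j$ to $j'$ is a branch $(\tau,F)$ at $x_j$ such that
$0<\tau(x_j)\leq T_1+1$ and $F(B_j)\cap B_{j'}\neq\emptyset$. A bounded number of
edges leave each index. The same is true of the edges entering $j'$, since $x_j$
must be $O(h)$-close to one of the boundedly many points of
$\overline\Sigma\cap\varphi^{[0,T_1+2]}x_{j'}$.

Put $\ell_j(x)=\langle\omega(x_j),x-x_j\rangle$. For an edge $e$ from $j$ to $j'$,
$y\in\mathbb B$, and $x=x_j+hy$, define
\begin{gather*}
f_e(y)=\frac{F(x)-x_{j'}}h,\qquad \tau_e(y)=\tau(x)-\ell_j(x)+\ell_{j'}(F(x)),\\
a_e(y)=\theta_j(x)\,p(x,\tau(x))\,\tilde\psi_{j'}(F(x))\,\alpha_{\tau(x)}(x).
\end{gather*}
The terms $\ell_j$ cancel along chains of edges. They have the effect of tilting
$B_j$ so that it is tangent to $E_s\oplus E_u$ at $x_j$.

View $\mathbb B$ as a subset of $\mathbb T^q=\mathbb R^q/2\pi\mathbb Z^q$. On
families $u=(u_j)_{j=1}^J$ of smooth vector valued functions on $\mathbb T^q$, define
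\begin{equation}
\label{e:L}
(L(\lambda)u)_j=\sum_{j'}\sum_{e:j\to j'}e^{-\lambda\tau_e}a_e\cdot(u_{j'}\circ f_e).
\end{equation}
Note that $a_e\in C_0^\infty(\mathbb B)$ and $f_e(\supp a_e)\subset\mathbb B$.

\begin{lemm}
\label{l:edges}
Put $G_j=G(x_j,\cdot)$. For each edge $e$ from $j$ to $j'$ we have on $\mathbb B$
\begin{gather}
\label{e:ed1}
|df_e|+|df_e^{-1}|\leq C,\qquad [df_e]'\leq Ch,\qquad
G_j(df_e^T\xi)\leq G_{j'}(\xi)-c|\xi|,\\
\label{e:ed2}
t_*/2\leq\tau_e\leq C,\qquad [\tau_e]'\leq Ch^{1+\beta},\qquad
|a_e|\leq C,\qquad [a_e]\leq e^{CN}.
\end{gather}
\end{lemm}

\begin{proof}
We have $df_e(y)=dF(x)=dF(x_j)+O(h)$ and $|F(x_j)-x_{j'}|\leq Ch$.
So~\eqref{e:ed1} follows from~\eqref{e:rN}, \eqref{e:G}, and the uniform continuity
of $G$ on $\{|\xi|=1\}$. Next, $\tau_e=\tau+O(h)$, and by~\eqref{e:omega}
$$
d\tau_e(y)=h\,dF(x_j)^T\big(\omega(x_{j'})-\omega(F(x_j))\big)+O(h^2)
=O(h^{1+\beta}).
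$$
The higher derivatives contribute $O(h^2)$ to $[\tau_e]'$, by~\eqref{e:rN}.

By~(B), $p(x,\tau(x))$ is the product of $1-\theta(F'(x))$ over the branches
$(\tau',F')$ at $x_j$ with $0<\tau'(x_j)<\tau(x_j)$. So $a_e$ is the product of
$\alpha_{\tau(x)}(x)$ and boundedly many factors $\psi\circ f$ or $1-\psi\circ f$.
As functions of $y$, the first factor has $[\alpha]\leq C$ and the maps $f$ have
$[f]'\leq C$, by~\eqref{e:rN}. Now use~\eqref{e:algebra} and~\eqref{e:cutoff}.
\end{proof}

\subsection{Anisotropic spaces and singular values}

Let $\Lambda\geq1$ be a large constant, fixed below. To the Fourier mode
$k\in\mathbb Z^q$ on the $j$th torus we assign a \emph{level} and a weight,
$$
m_j(k)=\big\lfloor\Lambda\arsinh(G_j(k)/N)\big\rfloor,\qquad
w_j(k)=\exp\Big(\frac{Nm_j(k)}{4\Lambda}\Big).
$$
Since $|\arsinh t|\leq\log(1+2|t|)$,
\begin{equation}
\label{e:w}
w_j(k)^{\pm1}\leq e^{CN}(1+|k|/N)^{N/4}.
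\end{equation}
Let $\cH$ be the Hilbert space with
$\|u\|_{\cH}^2=\sum_{j,k}w_j(k)^2|\hat u_j(k)|^2$. It contains $C^\infty$
continuously. The Fourier matrix of $L$ is
\begin{equation}
\label{e:matrix}
L(j,k;j',l)=\sum_{e:j\to j'}(2\pi)^{-q}\int
e^{i(l\cdot f_e(y)-k\cdot y)}e^{-\lambda\tau_e(y)}a_e(y)\,dy.
\end{equation}
Write $L=L_0+L_1$, where $L_0$ consists of the entries with $m_j(k)<m_{j'}(l)$. Thus
$L_0$ strictly lowers the level.

\begin{lemm}
\label{l:key}
There is $c_2>0$ such that, for $N$ large, $L_0(\lambda)$ and $L_1(\lambda)$ are
holomorphic in $\{\Re\lambda>-c_2N\}$, as bounded and as trace class operators on
$\cH$ respectively. In this half-plane $\|L_0\|\leq1/2$, and
\begin{equation}
\label{e:key}
\sum_m\log\big(1+2s_m(L_1)\big)\leq CN^nh^{-\delta}
\qquad\text{if }\ |\lambda|h^{1+\beta}\leq N.
\end{equation}
Moreover, $\|L_1\|\to0$ as $\lambda\to+\infty$ along the real axis.
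\end{lemm}

\begin{proof}
1. By Lemma~\ref{l:edges} and the bound on the number of edges at each index, $L$ is
holomorphic on $L^2$, with $\|L\|_{L^2\to L^2}\leq Ce^{Cc_2N}$. Let $\Pi_m$ be the
orthogonal projection onto the modes of level $m$. Then
$L_0=\sum_{r\geq1}\sum_{m\in\mathbb Z}\Pi_{m-r}L\Pi_m$. For fixed $r$, the terms act
between mutually orthogonal subspaces on which the weight is constant. Hence
$$
\|L_0\|_{\cH\to\cH}\leq Ce^{Cc_2N}\sum_{r\geq1}e^{-Nr/(4\Lambda)}\leq\frac12
$$
if $c_2$ is small and $N$ is large, depending on $\Lambda$.

2. Put $M=\max_e\sup[e^{-\lambda\tau_e}a_e]$. By~\eqref{e:algebra}
and~\eqref{e:ed2},
\begin{equation}
\label{e:M}
M\leq\exp(CN+C|\lambda|h^{1+\beta})\,\max_e\sup e^{-\tau_e\Re\lambda}.
\end{equation}
We claim that, with $R=|k|+|l|$,
\begin{equation}
\label{e:entries}
|L(j,k;j',l)|\leq e^{CN}M(1+R/N)^{-N}\qquad\text{if }m_j(k)\geq m_{j'}(l).
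\end{equation}
This is trivial for $R\leq N$, so let $R\geq N$. The condition on the levels implies
$$
\arsinh(G_{j'}(l)/N)-\arsinh(G_j(k)/N)<1/\Lambda.
$$
By the mean value theorem, $G_{j'}(l)-G_j(k)\leq CR/\Lambda$. On the other hand, put
$\eta=df_e(y)^Tl-k$. Then $R\leq C|l|+|\eta|$, and~\eqref{e:ed1} gives
$$
G_{j'}(l)-G_j(k)\geq c|l|-C|\eta|\geq c'R-C'|\eta|.
$$
These constants do not depend on $\Lambda$. Fixing $\Lambda$ large, we get
$|\eta|\geq c_0R$ on $\mathbb B$. For small $h$, Lemma~\ref{l:phase} therefore applies
to $\Phi=(l\cdot f_e(y)-k\cdot y)/R$ and yields~\eqref{e:entries}.

3. By~\eqref{e:w} and~\eqref{e:entries}, the entries of $L_1$ in the normalized
Fourier basis of $\cH$ are at most $e^{CN}M(1+R/N)^{-N/2}$. Write $L_1=WL_2$, where
$W$ is diagonal with entries $(1+|k|/N)^{-N/4}$. Since $N\geq8n$,
\begin{equation}
\label{e:sum}
\sum_{k\in\mathbb Z^q}(1+|k|/N)^{-N/8}\leq CN^q.
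\end{equation}
Thus $W$ is of trace class, and Schur's test gives $\|L_2\|\leq e^{CN}M$. This bound
is locally uniform in $\lambda$ and the entries are holomorphic, so $L_1$ is
holomorphic in trace norm. Since $\tau_e\geq t_*/2$ and $h$ is small, \eqref{e:M}
shows that $\|L_1\|\to0$ as $\lambda\to+\infty$.

4. If $|\lambda|h^{1+\beta}\leq N$, then $2\|L_2\|\leq e^{C_1N}$. As
$s_m(L_1)\leq\|L_2\|s_m(W)$, the sum in~\eqref{e:key} is at most
$$
CJ\sum_{k\in\mathbb Z^q}\log\big(1+e^{C_1N}(1+|k|/N)^{-N/4}\big).
$$
There are $O(N^q)$ terms with $|k|\leq e^{8C_1}N$, each of size $O(N)$. The remaining
terms are bounded by those of~\eqref{e:sum}. The total is $O(JN^{q+1})$,
and~\eqref{e:J} finishes the proof.
\end{proof}

The bounded operator $L_0+L_1$ agrees with~\eqref{e:L} on trigonometric polynomials,
hence on $C^\infty$.

\section{Dynamical determinants and the resolvent}
\label{s:det}

Let $N,h$ be as in Lemma~\ref{l:key}. Let $Z$ be the finite set of crossings of
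$\Sigma$ by a closed orbit or an open orbit segment, counted by their times. A
\emph{marking} is a subset $Y\subset Z$ together with a label $j(z)\in\{1,\dots,J\}$
for each $z\in Y$. Its \emph{weight} is
$$
\prod_{z\in Y}\theta_{j(z)}(z)\prod_{z\in Z\setminus Y}(1-\theta(z))\ \geq\ 0.
$$
The weights of all markings add up to $1$. The second product is the product of the
factors $p$ over the \emph{gaps}, that is, the arcs into which $Y$ cuts the orbit.

\subsection{The determinant}

\begin{lemm}
\label{l:det}
For $\Re\lambda>-c_2N$ we have $D(\lambda)=\det\big(1-(1-L_0)^{-1}L_1\big)$.
\end{lemm}

\begin{proof}
By analytic continuation we may take $\lambda$ real and large, so
that~\eqref{e:fred2} applies. Since $L_0$ lowers the level, $L_0^m$ has zero
diagonal. Hence $\tr(L^m-L_0^m)$ is the absolutely convergent sum of the diagonal
entries of $L^m$.

The diagonal blocks of $L^m$ are sums, over cycles of $m$ edges, of operators
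$u\mapsto a\cdot(u\circ f)$ with $a\in C_0^\infty(\mathbb B)$ and
$f(\supp a)\subset\mathbb B$. Insert the factor $e^{-\varepsilon|k|^2}$ in the sum
over $k$. One cycle then contributes
$$
\int\tr a(y)\,(2\pi)^{-q}\sum_ke^{-\varepsilon|k|^2+ik\cdot(f(y)-y)}\,dy
\ \xrightarrow[\varepsilon\to0]{}\ \sum_{f(y)=y}\frac{\tr a(y)}{|\det(I-df(y))|}.
$$
To justify the limit, note that the inner sum is the heat kernel of $\mathbb T^q$ and
that $|f(y)-y|<6<2\pi$ on $\supp a$. A fixed point in $\supp a$ gives a closed orbit
$\gamma$ in $\cU$, hence in $K$. It is nondegenerate because $df(y)$ is conjugate to
$\mathcal P_\gamma$.

Along a cycle the terms $\ell_j$ cancel, and $\tilde\psi_j\theta_j=\theta_j$. So a
cycle with a fixed point describes a marking of $\gamma$ with $m$ points, one of them
distinguished, and it contributes the weight of this marking times
$$
b_\gamma:=\frac{e^{-\lambda T_\gamma}\tr\alpha_\gamma}{|\det(I-\mathcal P_\gamma)|}.
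$$
Conversely, by~\eqref{e:stop} a marking of nonzero weight is nonempty and has all its
gaps shorter than $T_1$. By~(B), each gap comes from exactly one edge.

Parametrize $\gamma$ by $\mathbb R/T_\gamma\mathbb Z$. Two markings with
distinguished points give the same cycle and fixed point exactly when they differ by a
multiple of $T_\gamma^\sharp$. These $T_\gamma/T^\sharp_\gamma$ translations act
freely on the distinguished point. Therefore
$$
\frac1m\tr(L^m-L_0^m)=\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\,
b_\gamma\,\pi_m(\gamma),
$$
where $\pi_m(\gamma)\geq0$ is the total weight of the markings with $m$ points. Since
$\sum_{m\geq1}\pi_m(\gamma)=1$, summing over $m$ turns~\eqref{e:fred2}
into~\eqref{e:def}.
\end{proof}

\subsection{The resolvent}

Fix $C_0>0$ such that $1/2\leq|D|\leq2$ and $\|\bR\|_0\leq C$ on
$\{\Re\lambda\geq C_0\}$.

\begin{lemm}
\label{l:res}
The family $D\bR$ is holomorphic in $\{\Re\lambda>-c_2N\}$. If
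$-c_2N<\Re\lambda\leq C_0$ and $|\lambda|h^{1+\beta}\leq N$, then
$$
|D(\lambda)|+\|D(\lambda)\bR(\lambda)\|_N\leq\exp(CN^nh^{-\delta}).
$$
Here $C$ is independent of $h$ and $\lambda$. For a Gevrey system it is also
independent of $N$.
\end{lemm}

\begin{proof}
1. \emph{Localization near $K$.} Take $f,g$ as in the definition of $\|\cdot\|_N$.
Choose $T=C\log(1/h)$ so that the bound in Lemma~\ref{l:exp} is at most $c_1h$. Let
$\bX'$ be the transpose of $\bX$ and put
$$
f_t=e^{-(T+t)\bX}f,\qquad g_t=e^{-(T+t)\bX'}g.
$$
For large real $\lambda$,
\begin{equation}
\label{e:split}
\begin{aligned}
\langle\bR(\lambda)f,g\rangle={}&\int_0^{2T}e^{-\lambda t}
\langle e^{-t\bX}f,g\rangle\,dt\\
&+e^{-2\lambda T}\int_0^\infty\!\!\int_x e^{-\lambda t}
\big\langle\alpha_t(x)f_0(\varphi^{-t}x),g_0(x)\big\rangle\,dt.
\end{aligned}
\end{equation}
Where the last integrand is nonzero, the orbit of $x$ lies in $\cU$ during the times
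$[-t-T,T]$. So the segment from $\varphi^{-t}x$ to $x$ stays within $c_1h$ of $K$.

2. \emph{Reduction to $L$.} For each $j$ choose $T_j'\in[T_1,T_1+1]$ such that no
branch at $x_j$ takes the values $\pm T_j'$ on $B_j$. This is possible because there
are boundedly many branches, each varying by $O(h)$. For $x=x_j+hy\in B_j$ define
\begin{align*}
u_j(y)&=e^{\lambda\ell_j(x)}\theta_j(x)\int_0^{T_j'}e^{-\lambda t}p(x,t)f_t(x)\,dt,\\
v_j(y)&=h^qe^{-\lambda\ell_j(x)}\tilde\psi_j(x)
\int_0^{T_j'}e^{-\lambda t}p(\varphi^tx,t)g_t(x)\,dt.
\end{align*}
Here densities along $\Sigma$ are trivialized by the coordinates
$(x,t')\mapsto\varphi^{t'}x$. Split the integrals at the times $\pm\tau(x)$ given by
the branches at $x_j$. By~(B), each of $u_j,v_j$ becomes a sum of boundedly many
terms, each a product of cutoffs and an integral of a smooth function between smooth
limits. So $u_j,v_j\in C_0^\infty(\mathbb B)$, and they are entire in $\lambda$.

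Insert in the last integral of~\eqref{e:split} the sum of the weights of all markings
of the open segment from $\varphi^{-t}x$ to $x$. The empty marking has weight
$p(x,t)$, which vanishes for $t\geq T_1$ by step~1 and~\eqref{e:stop}.

Consider a marking with $m+1$ points $z_0,\dots,z_m$, listed backwards from $x$, and
labels $j_0,\dots,j_m$. Write $x=\varphi^{t'}z_0$, $z_{r+1}=\varphi^{-t_r}z_r$, and
$t=t'+t_0+\dots+t_m$. Its weight is
$$
p(\varphi^{t'}z_0,t')\prod_{r=0}^m\theta_{j_r}(z_r)\,p(z_r,t_r).
$$
If the weight and the integrand are nonzero, then $t',t_0,\dots,t_m<T_1$
by~\eqref{e:stop}. So the truncations at $T'_j$ have no effect, and by~(B) each of
$t_0,\dots,t_{m-1}$ comes from exactly one edge. Conversely, every chain of $m$ edges
describes such a marking. Change variables from $(x,t)$ to $(z_0,t',t_m)$. The terms
$\ell_j$ cancel, and the markings with $m+1$ points contribute exactly
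$$
\langle L^mu,v\rangle:=\sum_j\int\langle(L^mu)_j(y),v_j(y)\rangle\,dy.
$$
The rearrangement is justified because the weights are nonnegative. For large real
$\lambda$ we have $\|L\|_{\cH\to\cH}<1$, so
\begin{equation}
\label{e:formula}
\langle\bR(\lambda)f,g\rangle=\mathcal I(\lambda)
+e^{-2\lambda T}\langle(1-L)^{-1}u,v\rangle.
\end{equation}
Here $\mathcal I$ is the sum of the first term in~\eqref{e:split} and the
contribution of the empty marking. It involves only times up to $2T+T_1$, so it is
entire.

By Lemma~\ref{l:det} and~\eqref{e:fred1}, $D(\lambda)(1-L)^{-1}$ is bounded near the
zeros of $D$, hence holomorphic in $\{\Re\lambda>-c_2N\}$. Thus~\eqref{e:formula}
continues $D\bR$ holomorphically to this half-plane.

3. \emph{Estimates.} Under the hypotheses of the lemma, \eqref{e:fred1}
and~\eqref{e:key} give
$$
|D(\lambda)|+\|D(\lambda)(1-L)^{-1}\|_{\cH\to\cH}\leq\exp(CN^nh^{-\delta}).
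$$
Call a quantity \emph{moderate} if it is at most $\exp(CN\log^2(N/h))$, with $C$ as
in the statement. Since $n\geq2$ and $\delta>0$, we have
$N\log^2(N/h)\leq CN^nh^{-\delta}$. So it is enough to show that the other factors
in~\eqref{e:formula} are moderate. As $|\Re\lambda|\leq CN$, both $|\mathcal I|$ and
$|e^{-2\lambda T}|$ are at most $e^{CNT}$, which is moderate.

The Leibniz and Fa\`a di Bruno formulas of order $N$ have at most $N^{CN}$ terms.
Hence multiplying by, or composing with, a map whose derivatives of order $r\leq N$
are at most $C(N/h)^{Cr}$ increases $C^N$ norms by a factor at most $(N/h)^{CN}$. This
applies to the flow and to $\alpha_t$ along segments of bounded length in $\cU$, to
the branches, and to the cutoffs. In the Gevrey case the constants are independent of
$N$, because $r!^s\leq N^{sr}$. Since $|\lambda|\leq Nh^{-2}$, it also applies to the
exponentials in $u_j,v_j$, up to a factor $e^{CN}$.

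Applying this $O(T)$ times, we see that $f_t(x)$ and $g_t(x)$ have moderate $C^N$
norms on $(t,x)\in[0,T_1+1]\times\cU$. Hence so do $u_j$ and $v_j$. By~\eqref{e:J}
and~\eqref{e:w}, the norms of $u$ in $\cH$ and of $v$ in the dual of $\cH$ are
moderate.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:main}, \ref{t:count}, and~\ref{t:zeta}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $N$ can be arbitrarily large in Lemma~\ref{l:res}, $D\bR$ is entire. For the
bounds we may assume $\Re\lambda\leq C_0$. For part~1, fix a large $N$ with $c_2N>A$
and apply Lemma~\ref{l:res} with
$h=\min(r_N,\langle\lambda\rangle^{-1/(1+\beta)})$. For part~2,
use~\eqref{e:gevrey} and take, with $C$ large,
$$
N=\lceil C\sigma\rceil,\qquad
h=\min\big(cN^{1-s},(N/\langle\lambda\rangle)^{1/(1+\beta)}\big).
$$
The norms $\|\cdot\|_N$ decrease with $N$, so $C$ may be enlarged afterwards. The
last inequality of the theorem holds because $\sigma\leq\langle\lambda\rangle$ and
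$\delta/(1+\beta)\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Apply Jensen's formula to $D$ on the disk with center $C_0+iE$ and radius
$2(C_0+A+1)$, and on the disk with center $C_0$ and radius $2(C_0+r)$. At the centers
$|D|\geq1/2$, and Theorem~\ref{t:main} bounds $D$ on the disks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zeta}]
The continuation of $D$ and its bounds follow from
Lemmas~\ref{l:fredholm}, \ref{l:key}, and~\ref{l:det}, which use $(\cE,\bX)$ only on
an arbitrarily small neighborhood of $K$. Treating separately the finitely many
closed parts of $K$ on which $\dim E_s$ is constant, we may assume it is constant.

Following~\cite{BS}, we twist by the orientation bundle $o$ of $E_s$, a flat line
bundle which extends to a neighborhood of $K$. Let $\cE_0$ be the annihilator of $X$,
and let $D_m$ be the determinant of $\mathcal L_X+V$ on $\wedge^m\cE_0\otimes o$. We
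have $\det(I-\mathcal P_\gamma)=\sum_m(-1)^m\tr\wedge^m\mathcal P_\gamma$, and the
sign of this number is $(-1)^{\dim E_s}$ times the holonomy of $o$ along $\gamma$.
Comparing logarithms gives
$$
\zeta_V=\prod_{m=0}^{n-1}D_m^{(-1)^{m+\dim E_s}}.\qedhere
$$
\end{proof}

\section{Examples}
\label{s:ex}

\subsection{A potential on the full shift}

Fix integers $b\geq2$, $P\geq1$ and a number $B\geq3P+3$. Put
$\varepsilon_j=\exp(-B^j)$. On sequences $x=(x_0,x_1,\dots)$ of $b$ symbols, with
shift $\mathsf s$, define
$$
W(x)=\sum_{j\geq1}\varepsilon_j\mathbf 1[x_0=x_{Pj}]\in[0,1].
$$
Let $W_j$ be the $j$th partial sum and $S_mW=\sum_{r=0}^{m-1}W\circ\mathsf s^r$. For
integers $k\geq1$ put
$$
Z_k(z)=\exp\Big(-\sum_{m\geq1}\frac{z^m}m\sum_{\mathsf s^mx=x}e^{kS_mW(x)}\Big).
$$
The series converges near $0$, and
\begin{equation}
\label{e:small}
|\log Z_k(z)|\leq2be^k|z|\qquad\text{if }be^k|z|\leq1/2.
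\end{equation}

\begin{lemm}
\label{l:shift}
Each $Z_k$ is entire. There is $j_0$ such that for $j\geq j_0$ and
$1\leq k\leq B^j/10$, $Z_k$ has at least $b^{Pj}$ zeros in
$\{|z|\leq\varepsilon_j^{-2}\}$.
\end{lemm}

\begin{proof}
Let $\mathcal F_m$ be the space of functions of $x_0,\dots,x_{m-1}$, with the
supremum norm, and let $\mathcal T_Uf(x)=\sum_ae^{U(ax)}f(ax)$. For $J\geq j$, the
operator $\mathcal T_{kW_J}$ acts on $\mathcal F_{PJ}$. Computing the traces of its
powers shows that $\det(1-z\mathcal T_{kW_J})$ is given by the formula for $Z_k$ with
$W_J$ in place of $W$. Write $\varepsilon=\varepsilon_j$. For large $j$ we have
$M:=bke^k\leq\varepsilon^{-1/4}$.

1. Let $f\in\mathcal F_{Pj}$. Write $u=(x_0,\dots,x_{Pj-2})$, $a'=x_{Pj-1}$, and
$\kappa=e^{k\varepsilon}-1\geq\varepsilon$. Then
$$
\mathcal T_{kW_j}f(u,a')=\sum_a\big(1+\kappa\mathbf 1[a=a']\big)\,
e^{kW_{j-1}(a,u)}f(a,u).
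$$
The matrix in parentheses has inverse
$\kappa^{-1}\big(\mathbf 1[a=a']-(b+\kappa)^{-1}\big)$, of norm at most $2/\kappa$.
Since $W_{j-1}\geq0$,
\begin{equation}
\label{e:lower}
\|\mathcal T_{kW_j}f\|\geq\tfrac12\varepsilon\|f\|,\qquad f\in\mathcal F_{Pj}.
\end{equation}
Moreover, $\mathcal T_{kW_j}$ maps $\mathcal F_{m+1}$ to $\mathcal F_m$ for
$m\geq Pj$. So on $\mathcal F_{PJ}$ it has $b^{Pj}$ eigenvalues of modulus at least
$\varepsilon/2$, and the others vanish.

2. Let $U=kW_j+tk(W_J-W_j)$, $0\leq t\leq1$. We claim that $\mathcal T_U$ has no
eigenvalue of modulus $\varepsilon^2$ on $\mathcal F_{PJ}$. Otherwise take an
eigenfunction with $\|f\|=1$. Let $o_m$ be the maximum of $|f(x)-f(x')|$ over pairs
agreeing in the first $m$ symbols. Then $o_{PJ}=0$, and the eigenvalue equation gives
$$
\varepsilon^2o_m\leq M(o_{m+1}+2\varepsilon_{j+r})
\qquad\text{for }P(j+r-1)\leq m<P(j+r),\ r\geq1.
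$$
We have $M\varepsilon^{-2}\leq\varepsilon^{-3}$,
$\varepsilon_{j+r}=\varepsilon^{B^r}$, and $B^r\geq(3P+3)r$. Iterating, we get for
large $j$
$$
o_{Pj}\leq2P\sum_{r\geq1}\varepsilon^{B^r-3Pr}
\leq2P\sum_{r\geq1}\varepsilon^{3r}\leq\varepsilon^2.
$$
Take $f_0\in\mathcal F_{Pj}$ with $\|f-f_0\|\leq\varepsilon^2$. Since
$\|\mathcal T_U-\mathcal T_{kW_j}\|\leq2M\varepsilon_{j+1}$,
$$
\|\mathcal T_{kW_j}f_0\|\leq\varepsilon^2+2M\varepsilon_{j+1}+M\varepsilon^2
\leq4\varepsilon^{7/4}.
$$
For large $j$ this contradicts~\eqref{e:lower}.

3. By continuity in $t$, $\mathcal T_{kW_J}$ has exactly $b^{Pj}$ eigenvalues of
modulus greater than $\varepsilon_j^2$. For fixed $k$ this holds for all large
$j\leq J$, and $\sum_jb^{P(j+1)}\varepsilon_j^2<\infty$. So the sum of the moduli of
the eigenvalues is bounded independently of $J$, and the polynomials
$\det(1-z\mathcal T_{kW_J})$ are locally uniformly bounded. They converge to $Z_k$
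near $0$, hence on $\mathbb C$ by Vitali's theorem. Hurwitz's theorem gives the zeros.
\end{proof}

\subsection{Gevrey horseshoes}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
1. \emph{The flow.} Recall that $q=n-1\geq2$. Define $\mu\in(0,1/2)$ by
$\mu^\delta=2^{-q}$ and put $b=2^{q-1}$. Choose $b$ disjoint closed intervals
$I_a\subset[0,1]$ of length $\mu^{q-1}$ and $b$ disjoint closed cubes
$Q_a\subset[0,1]^{q-1}$ of side $\mu$. Near $I_a\times[0,1]^{q-1}$, let $F$ be the
affine map with linear part $\operatorname{diag}(\mu^{1-q},\mu,\dots,\mu)$ taking
this box onto $[0,1]\times Q_a$. The maximal invariant set $K_0$ is a product of two
Cantor sets, coded by the two-sided shift on $b$ symbols. Suspending $F$ with roof
$1$ gives an analytic vector field $X=\partial_t$ near a hyperbolic set $K$.

Near $K_0$, the map $F$ multiplies the distance to the first Cantor set by
$\mu^{1-q}$, and $F^{-1}$ multiplies the distance to the second by $\mu^{-1}$. Let
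$\varrho$ be comparable to $\dist(\cdot,K)$ and smooth outside $K$,
see~\cite[\S VI.2]{St}. For large $T$, the function
$\tilde\varrho=\int_{-T}^T(T-|t|)\,\varrho\circ\varphi^t\,dt$ then satisfies
$$
X^2\tilde\varrho=\varrho\circ\varphi^T+\varrho\circ\varphi^{-T}-2\varrho>0
$$
near $K$ and outside $K$. For a small regular value $\varepsilon$, the set
$\cU=\{\tilde\varrho<\varepsilon\}$ satisfies (H1) and~(H2), with trapped set $K$.

2. \emph{The potential.} For a large integer $\ell$ put
$$
P=q\ell,\qquad B=\mu^{-(q-1)\ell/(s-1)}\geq3P+3,\qquad
h_j=\mu^{(q-1)\ell j}=(B^j)^{1-s}.
$$
Then
\begin{equation}
\label{e:bPj}
b^{Pj}=h_j^{-\delta}=(B^j)^{(s-1)\delta}.
\end{equation}
Fixing the symbols $x_m$ with $-(q-1)\ell j\leq m\leq\ell j$ cuts $K_0$ into
$b^{Pj+1}$ pieces, of diameter at most $Ch_j$ and at mutual distance at least $ch_j$.
So~\eqref{e:delta} holds and $K$ has box dimension $1+\delta$.

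Apply~\eqref{e:hormander} with $d_m=c'(m+B^j)^{-s}$, whose sum is less than $ch_j$
for small $c'$. We get $\chi_j\in C_0^\infty(\mathbb R^q;[0,1])$, equal to
$\mathbf 1[x_{-(q-1)\ell j}=x_{\ell j}]$ on $K_0$, such that for $|\nu|=m$
$$
|\partial^\nu\chi_j|\leq C^m(m+B^j)^{sm}\leq C_1^m\,m!^s\,e^{B^j/2}.
$$
The last step uses $y^m\leq m!\,e^y$ with $y=(m+B^j)/(2s)$. Hence
$\sum\varepsilon_j\chi_j$ is $s$-Gevrey. Take an $s$-Gevrey function $\eta\geq0$
supported in $(0,1)$ with integral $1$, and put
$$
V(y,t)=\eta(t)\sum_j\varepsilon_j\chi_j(y).
$$
The integral of $V$ over the closed orbit of period $m$ coded by $x$ is $S_mW(x)$.

3. \emph{The resonances.} For a closed orbit of period $m$, geometric series give
$$
|\det(I-\mathcal P_\gamma)|^{-1}=\sum_{\nu\in\mathbb N_0^q}c_\nu^m,\qquad
c_\nu=\mu^{(q-1)(1+\nu_1)+\nu_2+\dots+\nu_q}.
$$
So the determinant of $\bX=X-V$ is
$$
D(\lambda)=\prod_\nu Z_1(c_\nu e^{-\lambda}),
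$$
and by~\eqref{e:small} the product converges for all $\lambda$. Each zero $z$ of
$Z_1$ gives the resonances $\log c_\nu-\log z+2\pi il$, $l\in\mathbb Z$. Take
$|\nu|,|l|\leq B^j$ and the zeros from Lemma~\ref{l:shift}, which satisfy
$|\log z|\leq CB^j$ by~\eqref{e:small}. By~\eqref{e:bPj},
\begin{equation}
\label{e:count}
\mathcal N(CB^j)\geq c\,(B^j)^{n+(s-1)\delta},\qquad j\geq j_0.
\end{equation}
As $\mathcal N$ is nondecreasing, this is the lower bound. The upper bound is
Theorem~\ref{t:count}.

4. \emph{Removing the potential.} Let $\delta<n-2$. Construct $X,V$ as above in
dimension $n-1$, add a variable $w\in\mathbb R$, and consider the $s$-Gevrey vector
field $X+(V-2)w\partial_w$ with no potential. Since
$\sum\varepsilon_j\chi_j\leq1$, the direction $\partial_w$ is uniformly contracted.
So $K\times\{0\}$ is hyperbolic, and the argument of step~1 gives a strictly convex
neighborhood of it. The new direction multiplies
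$|\det(I-\mathcal P_\gamma)|^{-1}$ by $\sum_{k\geq1}e^{k(S_mW(x)-2m)}$. Therefore
$$
D(\lambda)=\prod_{k\geq1}\ \prod_{\nu\in\mathbb N_0^{n-2}}Z_k(c_\nu e^{-\lambda-2k}),
$$
again convergent by~\eqref{e:small}. Counting as in step~3, and also over
$1\leq k\leq B^j/10$, we obtain~\eqref{e:count}.
\end{proof}

\end{document}
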